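\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=28mm]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\OO}{\mathbb O}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SL}{\mathrm{SL}}
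\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\FF}{F_{4(-20)}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ree}{Re}
\DeclareMathOperator{\Imm}{Im}
\DeclareMathOperator{\diam}{diam}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*,itemsep=3pt}
\title{Kazhdan lattices of rank one and the local lifting property}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove that the full $C^*$-algebra of every lattice in $\Sp(n,1)$, $n\ge4$,
or in $\FF$ fails the local lifting property, and even fails to embed locally
into $C^*(\F_\infty)$. The same holds for non-uniform lattices in $\Sp(3,1)$.
We apply Roydor's lifting theorem for amenable traces to an amalgamated product
inside the lattice, twisted by a character of the amalgamated subgroup.
For uniform lattices in $\Sp(n,1)$, the rigidity of the two factors comes from
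the Hodge index theorem. To our knowledge, this gives the first residually
finite hyperbolic groups without the local lifting property.
\end{abstract}
\maketitle

\section{Introduction}

A unital $C^*$-algebra has Kirchberg's \emph{local lifting property} (LLP) if
every unital completely positive (u.c.p.) map from it into a quotient
$C^*$-algebra has a u.c.p.\ lifting on each finite-dimensional operator
subsystem \cite{Kirchberg}. It is an open question whether the full
$C^*$-algebra of an infinite group with property $(T)$ can have the LLP; see
\cite[Question~1.9]{FFW} and \cite{Pisier}. We address it for the Kazhdan
lattices of real rank one, namely the lattices in $\Sp(n,1)$, $n\ge2$, and in
the exceptional group $\FF$.

We shall rule out a weaker property. For a $C^*$-algebra $A$, put
\[
d_f(A)=\sup_E\ \inf_F\ d_{\mathrm{cb}}(E,F),
\]
where $E\subset A$ and $F\subset C^*(\F_\infty)$ are subspaces of the same
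finite dimension and $d_{\mathrm{cb}}$ is the completely bounded Banach--Mazur
distance. One says that $A$ \emph{locally embeds into $C^*(\F_\infty)$} when
$d_f(A)=1$. This notion goes back to Junge and Pisier \cite{JP}, and it is
implied by the LLP.

The first explicit groups without the LLP are due to Thom \cite{Thom}.
Ioana, Spaas and Wiersma \cite{ISW} obtained many more, including $\SL_n(\Z)$
for $n\ge3$, from finite-dimensional projective representations whose
multipliers tend to $1$ but are non-trivial on a relatively rigid subgroup.
Roydor \cite{Roydor} observed that an amenable trace turns local embeddability
into a lifting property, and deduced that $d_f(C^*(\SL_3(\Z)))=\infty$.
More recently, Roydor \cite{RoydorF2} and Ioana \cite{Ioana} showed that
$\F_2\times\F_2$ fails the LLP. These results leave out the lattices of rank
one. Such lattices do not contain $\F_2\times\F_2$, and they are not known to
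have projective representations of the required kind. The cohomological
criteria of \cite{ISW} which dispense with finite-dimensional representations
concern only the stronger, global, lifting property.

In Section~\ref{sec:twist}, we apply Roydor's observation to an amalgamated
product $P*_CP'$ of two rigid groups (Theorem~\ref{thm:criterion}). The
representations that we use are genuine on each factor, and disagree on $C$ by
a small character. They can be built from congruence quotients alone.

The rest of the paper finds such products inside lattices $\Gamma$. We obtain
\[
d_f(C^*(\Gamma))=\infty,
\]
and hence the failure of the LLP, for all non-uniform lattices in $\Sp(n,1)$
with $n\ge3$ (Theorem~\ref{thm:nonuniform}), all uniform lattices in $\Sp(n,1)$
with $n\ge4$ (Theorem~\ref{thm:uniform}), and all lattices in $\FF$
(Theorem~\ref{thm:F4}). The uniform lattices are residually finite hyperbolic
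groups. The uniform quaternionic case needs a source of relative property $(T)$
other than quaternionic sublattices, which Section~\ref{sec:Hodge} provides.
We do not settle the case of $\Sp(2,1)$, nor that of uniform lattices in
$\Sp(3,1)$; see Remark~\ref{rem:open}.

We record the results of \cite{Roydor} that we need. For amenable traces, see
\cite{Brown}.

\begin{proposition}[{\cite[Propositions~1.1 and~4.2]{Roydor}}]\label{prop:Roydor}
Let $A$ be a unital $C^*$-algebra.
\begin{enumerate}
\item Either $d_f(A)=1$ or $d_f(A)=\infty$.
\item Suppose that $d_f(A)=1$. Let $N$ be a von Neumann algebra with a faithful
normal tracial state $\sigma$, and let $\pi:A\to N$ be a unital
$*$-homomorphism such that $\sigma\circ\pi$ is amenable. Then, for every unital
surjective $*$-homomorphism $B\to N$ and every finite-dimensional operator
system $E\subset A$, the map $\pi|_E$ has a u.c.p.\ lifting $E\to B$.
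\end{enumerate}
\end{proposition}

\begin{remark}\label{rem:subgroups}
If $L\le\Gamma$, then $C^*(L)\subset C^*(\Gamma)$, so
$d_f(C^*(L))\le d_f(C^*(\Gamma))$. If $L$ has finite index $m$, induction of
representations embeds $C^*(\Gamma)$ into $M_m(C^*(L))$, and local
embeddability passes to matrix algebras \cite[Proposition~2.4]{Roydor}.
Thus $d_f(C^*(\Gamma))$ depends only on the commensurability class of $\Gamma$.
\end{remark}

\section{Amenable traces and twisted amalgams}\label{sec:twist}

A pair $(P,C)$ of countable groups $C\le P$ has \emph{relative property $(T)$}
if every unitary representation of $P$ with almost invariant vectors has a
non-zero $C$-fixed vector. By \cite[Theorem~1.2]{Jolissaint}, there are then a
finite set $F\subset P$ and $\varepsilon>0$ such that, in any unitary
representation of $P$, every $(F,\varepsilon)$-invariant unit vector is within
$1/2$ of the space of $C$-fixed vectors.

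\begin{theorem}\label{thm:criterion}
Let $L=P*_CP'$ be a countable group, and let $(L_n)$ be a decreasing sequence of
normal subgroups of finite index with trivial intersection. Assume that
\begin{enumerate}
\item $(P,C)$ and $(P',C)$ have relative property $(T)$;
\item some non-zero homomorphism $\phi:C\to\Z$ satisfies
$\bigcap_n\phi(C\cap L_n)=\{0\}$.
\end{enumerate}
Then $d_f(C^*(L))=\infty$.
\end{theorem}

Condition (ii) is automatic when $C$ is infinite cyclic.

\begin{proof}
We may assume that $\phi$ is onto. Write $\phi(C\cap L_n)=m_n\Z$. Then
$m_n\to\infty$, and we may assume that $m_n\ge2$. The characters
\[
\chi_n(c)=\exp\bigl(2\pi i\phi(c)/m_n\bigr)\qquad(c\in C)
\]
are non-trivial and tend pointwise to $1$.

Put $Q_n=L/L_n$ and $d_n=|Q_n|$, and let $\lambda_n$ be the representation of
$L$ on $\ell_2(Q_n)$. The normalized traces of the $\lambda_n$ converge to the
canonical trace $\tau$ of $C^*(L)$. Hence $\tau$ is amenable
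\cite[Theorem~3.1.6]{Brown}.

The character $\chi_n$ factors through the image of $C$ in $Q_n$, which acts
freely on $Q_n$. So there is a function $w_n:Q_n\to\mathbb T$ with
$w_n(cx)=\chi_n(c)w_n(x)$ for $c\in C$ and $x\in Q_n$. View $w_n$ as a diagonal
unitary, and define representations of $P$ and $P'$ by
\[
\alpha_n(g)=\lambda_n(g)\quad(g\in P),\qquad
\beta_n(g)=w_n\lambda_n(g)w_n^*\quad(g\in P').
\]
They satisfy
\begin{equation}\label{eq:twist}
\beta_n(c)=\chi_n(c)\alpha_n(c)\qquad(c\in C).
\end{equation}
Let $N$ be the tracial ultraproduct of the algebras $M_{d_n}$ along a free
ultrafilter $\omega$. The representations of $P$ and $P'$ in $N$ given by
$(\alpha_n)$ and $(\beta_n)$ agree on $C$. They therefore define a
$*$-homomorphism $\pi:C^*(L)\to N$. For $g\in L$, the unitary $\pi(g)$ is
represented by monomial matrices with the same underlying permutations as
$\lambda_n(g)$. If $g\ne e$, these permutations eventually have no fixed point.
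Thus the trace of $N$ pulls back under $\pi$ to $\tau$.

Suppose that $d_f(C^*(L))=1$. Choose finite sets $F\subset P$, $F'\subset P'$
and $\varepsilon>0$ as above for the two pairs. Apply
Proposition~\ref{prop:Roydor} to the quotient map $\prod_nM_{d_n}\to N$ and the
operator system generated by $F\cup F'$. After extending the coordinates of the
lifting by Arveson's theorem, we have u.c.p.\ maps $\varphi_n:C^*(L)\to M_{d_n}$
with
\[
\lim_\omega\|\varphi_n(g)-\alpha_n(g)\|_2=0\quad(g\in F),\qquad
\lim_\omega\|\varphi_n(g)-\beta_n(g)\|_2=0\quad(g\in F').
\]
Let $\varphi_n=J_n^*\rho_n(\cdot)J_n$ be a Stinespring dilation on a Hilbert
space $K_n$. As in \cite{ISW}, we pass to the Hilbert--Schmidt operators
$T:\ell_2(Q_n)\to K_n$. The formulas
\[
\sigma_n(g)T=\rho_n(g)T\alpha_n(g)^*,\qquad
\sigma_n'(g)T=\rho_n(g)T\beta_n(g)^*
\]
define unitary representations of $P$ and of $P'$ on this space. The unit vector
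$\xi_n=d_n^{-1/2}J_n$ satisfies
\[
\|\sigma_n(g)\xi_n-\xi_n\|^2
=2-2\Ree\tr_{d_n}\bigl(\varphi_n(g)\alpha_n(g)^*\bigr)
\le2\|\varphi_n(g)-\alpha_n(g)\|_2,
\]
and likewise for $\sigma_n'$ and $\beta_n$. Hence, for some $n$, it is
$(F,\varepsilon)$-invariant for $\sigma_n$ and $(F',\varepsilon)$-invariant for
$\sigma_n'$. Its projections onto the fixed spaces of $\sigma_n(C)$ and
$\sigma_n'(C)$ then both have squared norm at least $3/4$.

By \eqref{eq:twist}, the fixed space of $\sigma_n'(C)$ is the
$\chi_n$-eigenspace of $\sigma_n|_C$. Since $\chi_n\ne1$, the two fixed spaces
are orthogonal. This contradicts $\|\xi_n\|=1$, and
Proposition~\ref{prop:Roydor}(i) finishes the proof.
\end{proof}

\begin{remark}
The pair $(\alpha_n,\beta_n)$ determines a projective representation of $L$.
In contrast with \cite{ISW} and \cite{Roydor}, its multiplier is a coboundary on
each of the rigid subgroups. The obstruction is that the two trivializations
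differ on $C$.
\end{remark}

\section{Non-uniform quaternionic lattices}\label{sec:nonuniform}

For $n\ge2$, the group $\Sp(n,1)$ and its lattices have property $(T)$
\cite{BHV}. These lattices, and those of $\FF$, are arithmetic
\cite{Corlette,GS}. For $\Sp(n,1)$ this has the following meaning; see
\cite{EK}. There are a totally real field $k\subset\R$, a totally definite
quaternion algebra $D$ over $k$, and a hermitian form $h$ on the right
$D$-module $D^{n+1}$, of signature $(n,1)$ at the given real place and definite
at the others. The lattice is commensurable, up to conjugation, with the group
of integral points of the isometry group $\mathbf G$ of $h$. It is non-uniform
exactly when $k=\Q$, and in that case all forms of signature $(n,1)$ over $D$
are isometric.

\begin{theorem}\label{thm:nonuniform}
If $\Gamma$ is a non-uniform lattice in $\Sp(n,1)$ and $n\ge3$, then
$d_f(C^*(\Gamma))=\infty$.
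\end{theorem}

\begin{proof}
By Remark~\ref{rem:subgroups}, we may assume that $n=3$, that
\[
h(x,y)=\bar x_0y_1+\bar x_1y_0+\bar x_2y_2+\bar x_3y_3,
\]
and that $\Gamma$ is the isometry group of $\cO^4$ for an order $\cO\subset D$.
Write $\Gamma(m)$ for the principal congruence subgroup of level $m$. Non-zero
elements of $\cO$ have modulus at least $1$, so a unit of $\cO$ congruent to $1$
modulo $3$ equals $1$.

Put $f=e_3$ and $f'=e_3-6e_0$. Both are unit vectors orthogonal to the isotropic
vector $e_0$. Let $P$ and $P'$ be the stabilizers of $f$ and $f'$ in
$\Gamma(3)$. They are lattices in copies of $\Sp(2,1)$, so they have property
$(T)$. Their intersection $C$ is the stabilizer of $e_0$ in either of them.
We claim that $L=\langle P,P'\rangle$ is $P*_CP'$.

If $g\in\Gamma(3)$ and $h(e_0,ge_0)=0$, then $ge_0=e_0u$ for a unit $u$ of
$\cO$, and hence $ge_0=e_0$. Therefore
\begin{equation}\label{eq:Shimizu}
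|h(e_0,ge_0)|\ge1\qquad\bigl(g\in(P\cup P')\setminus C\bigr).
\end{equation}
For isotropic vectors $u,v$ and a negative vector $y$ in $\HH^4$, one has
\begin{equation}\label{eq:isotropic}
|h(u,v)|\,|h(y,y)|\le2|h(u,y)|\,|h(v,y)|.
\end{equation}
Indeed, normalize $h(y,y)=-1$. The components of $u$ along $y$ and in the
positive definite space $y^\perp$ both have length $|h(u,y)|$, and similarly
for $v$. Now apply the Cauchy--Schwarz inequality.

Within the set of negative vectors, consider
\[
U=\{x:|h(f,x)|\le2|h(e_0,x)|\},\qquad
U'=\{x:|h(f',x)|\le2|h(e_0,x)|\}.
\]
These sets are disjoint, because $h(f,x)-h(f',x)=6h(e_0,x)\ne0$. Let
$g\in P\setminus C$, and let $x\notin U$ be negative. Write $x=y+f\mu$ with
$y\perp f$, so that $h(y,y)<-|\mu|^2$. Applying \eqref{eq:Shimizu} and
\eqref{eq:isotropic} to $e_0$, $g^{-1}e_0$ and $y$ gives
\[
|\mu|^2\le2|h(e_0,x)|\,|h(e_0,gx)|<|\mu|\,|h(e_0,gx)|.
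\]
Since $|\mu|=|h(f,gx)|$, we get $gx\in U$. In the same way, every element of
$P'\setminus C$ maps the complement of $U'$ into $U'$. The negative vector
$e_1+100e_3-10^4e_0$ lies outside $U\cup U'$, and every non-empty alternating
word in $P\setminus C$ and $P'\setminus C$ sends it into $U\cup U'$. This proves
the claim.

For $c\in C$, the vector $ce_2$ is orthogonal to $e_0$ and $e_3$, and its
$e_2$-coordinate is a unit congruent to $1$ modulo $3$. Thus
$ce_2=e_2+e_0\beta(c)$, where $\beta:C\to\cO$ is a homomorphism. Put
$\phi=\beta+\bar\beta:C\to\Z$. It does not vanish on the element of $C$ given by
\[
e_1\mapsto e_1-6e_2-18e_0,\qquad e_2\mapsto e_2+6e_0,
\]
and $\phi(C\cap\Gamma(m))\subset m\Z$ for every $m$. Theorem~\ref{thm:criterion}
applies with $L_m=L\cap\Gamma(m!)$, and Remark~\ref{rem:subgroups} concludes.
\end{proof}

\section{Relative property $(T)$ from the Hodge index theorem}\label{sec:Hodge}

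For a uniform lattice, the preceding construction is not available. Two
quaternionic subspaces containing a common geodesic contain a whole quaternionic
line. If their stabilizers are cocompact, they then meet in a non-amenable group,
for which we cannot check condition (ii) of Theorem~\ref{thm:criterion}. We shall
instead use complex hyperbolic planes, which can meet in a single geodesic.
Their lattices do not have property $(T)$, but they become rigid once enough of
their surface subgroups are rigid.

Let $W$ be the complex hyperbolic plane. For a complex geodesic $c\subset W$,
let $\varrho_c$ be the function equal to $|z_2|^2/(1-|z|^2)$ in a ball model
where $c=\{z_2=0\}$. It depends only on the distance to $c$. Fix a smooth cut-off
function $\kappa$ equal to $1$ near $0$. By the Poincar\'e--Lelong formula, the
current
\[
\theta_c=[c]-\frac{i}{2\pi}\partial\bar\partial
\bigl(\kappa(\varrho_c)\log\varrho_c\bigr)
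\]
is a smooth closed real $(1,1)$-form. We choose $\kappa$ so that $\theta_c$ is
supported in the $1$-neighbourhood of $c$. The assignment $c\mapsto\theta_c$ is
equivariant under holomorphic isometries.

\begin{definition}
Let $\Lambda$ act freely, properly and cocompactly on $W$ by holomorphic
isometries, and put $S=\Lambda\backslash W$. A \emph{geodesic divisor} for
$\Lambda$ is a finite union $\cC$ of $\Lambda$-orbits of complex geodesics $c$
with cocompact stabilizers $\Lambda_c$, together with $\Lambda$-invariant
weights $m_c>0$. The locally finite sum $\theta_\cC=\sum_cm_c\theta_c$ descends
to $S$, where it is Poincar\'e dual to the weighted sum of the image curves.
We call $\cC$ \emph{positive} if $\int_S\theta_\cC\wedge\theta_\cC>0$.
\end{definition}

The next result is a version, with unitary coefficients, of the idea behind
Nori's weak Lefschetz theorem \cite{Nori}; see also \cite{NR}.

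\begin{proposition}\label{prop:Hodge}
Let $\cC$ be a positive geodesic divisor for $\Lambda$. Let $P$ be a countable
group containing $\Lambda$, in which each $\Lambda_c$, $c\in\cC$, lies in a
subgroup with property $(T)$. Then $(P,\Lambda)$ has relative property $(T)$.
\end{proposition}

\begin{proof}
Suppose that $\pi$ is a unitary representation of $P$ on $H$ with a sequence
$(\xi_n)$ of almost invariant unit vectors, and with no non-zero
$\Lambda$-fixed vector. Regard $H$ as a real Hilbert space, and form the flat
bundle over $S$ associated with $\pi|_\Lambda$. For a smooth closed $(1,1)$-form
$\Theta$ with values in this bundle, put
\[
I(\Theta)=\int_S\langle\Theta\wedge\Theta\rangle.
\]

We first show that $I(\Theta)\le0$. If a real $(1,1)$-form $\alpha$ has
eigenvalues $a,b$ with respect to the K\"ahler form, then
$\alpha\wedge\alpha=2ab\,\mathrm{vol}\le\frac12(\tr\alpha)^2\,\mathrm{vol}$.
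Sum this inequality over an orthonormal basis of $H$. Together with Stokes'
theorem, it gives
\begin{equation}\label{eq:index}
I(\Theta)=I(\Theta+dd^cs)\le\tfrac12\|\tr\Theta+\tr dd^cs\|_{L_2}^2
\end{equation}
for every smooth section $s$. Now $\tr dd^c$ is a non-zero multiple of the
Laplacian $\Delta$, and the sections $\Delta s$ are dense in $L_2$. Indeed, an
$L_2$-section orthogonal to all of them lifts to a weakly harmonic map $W\to H$.
This map is smooth by the mean value property, and constant by integration by
parts on $S$. Its value is $\Lambda$-fixed, hence zero. So the right-hand side of
\eqref{eq:index} can be made arbitrarily small.

For $c$ in a set of orbit representatives of $\cC$, let $\xi_{n,c}$ be the
projection of $\xi_n$ onto the $\Lambda_c$-fixed vectors, and put
$\xi_{n,gc}=\pi(g)\xi_{n,c}$ for $g\in\Lambda$. By property $(T)$ and almost
invariance, $\|\xi_{n,c}-\xi_n\|\to0$ for every $c\in\cC$. The form
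$\Theta_n=\sum_cm_c\theta_c\otimes\xi_{n,c}$ is closed, equivariant and of type
$(1,1)$. On a relatively compact fundamental domain $\Omega\subset W$, only
finitely many $\theta_c$ are non-zero. Hence
\[
I(\Theta_n)=\sum_{c,c'}m_cm_{c'}\langle\xi_{n,c},\xi_{n,c'}\rangle
\int_\Omega\theta_c\wedge\theta_{c'}
\longrightarrow\int_S\theta_\cC\wedge\theta_\cC>0,
\]
a contradiction.
\end{proof}

\section{Uniform quaternionic lattices}\label{sec:uniform}

We begin with two lemmas, which will also serve in the last section. Let $X$ be
a symmetric space of negative curvature, and let $p_Y$ denote the nearest point
projection onto a closed convex set $Y\subset X$. This map is $1$-Lipschitz.
Since $X$ is Gromov hyperbolic, there is $\delta>0$, depending only on $X$, with
the following standard property:
\begin{equation}\label{eq:contract}
d(p_Yx,p_Yx')>\delta\quad\Longrightarrow\quad
[x,x']\text{ passes within $\delta/4$ of $p_Yx$ and of $p_Yx'$}.
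\end{equation}
The first lemma is a form of Behrstock's inequality \cite{Behrstock}. It plays
the role of a combination theorem in the style of Gitik \cite{Gitik}.

\begin{lemma}\label{lem:chain}
Let $Y_0,\dots,Y_m\subset X$, $m\ge2$, be non-empty closed convex sets such that
\[
d\bigl(p_{Y_i}(Y_{i-1}),\,p_{Y_i}(Y_{i+1})\bigr)>2\delta\qquad(0<i<m).
\]
Then $Y_0\cap Y_m=\emptyset$.
\end{lemma}

\begin{proof}
Under the hypothesis of \eqref{eq:contract}, we have
$d(x,x')\ge d(x,Y)+d(p_Yx,x')-\delta/2>d(x,Y)$. Taking $x'=p_{Y'}x$, we see that
\begin{equation}\label{eq:farther}
d\bigl(p_Yx,p_Y(Y')\bigr)>\delta\quad\Longrightarrow\quad d(x,Y')>d(x,Y).
\end{equation}
Fix $x\in Y_0$. The inequality $d(p_{Y_i}x,p_{Y_i}(Y_{i-1}))\le\delta$ holds for
$i=1$. If it holds for some $i<m$, then $d(p_{Y_i}x,p_{Y_i}(Y_{i+1}))>\delta$,
so $d(x,Y_{i+1})>d(x,Y_i)$. By \eqref{eq:farther} with the two sets exchanged,
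it then holds for $i+1$. Thus $d(x,Y_m)>d(x,Y_1)\ge0$.
\end{proof}

Let $\mathbf G\subset\mathrm{GL}_N$ be a $k$-group defining arithmetic lattices
for $X$, and let $\Gamma\le\mathbf G(\cO_k)$ be a torsion-free congruence
subgroup. For a non-zero ideal $\fa\subset\cO_k$, let $\Gamma(\fa)$ be the kernel
of reduction modulo $\fa$ on $\Gamma$.

\begin{lemma}\label{lem:separation}
Let $\mathbf H\le\mathbf G$ be a $k$-subgroup such that
$H=\Gamma(\fa)\cap\mathbf H(k)$ acts cocompactly on a closed set $Y\subset X$,
and let $R>0$. For all but finitely many primes $\fp$,
\[
d(Y,gY)>R\qquad\bigl(g\in H\Gamma(\fa\fp)\setminus H\bigr).
\]
\end{lemma}

\begin{proof}
The elements $g\in\Gamma(\fa)\setminus H$ with $d(Y,gY)\le R$ form finitely many
double cosets $Hg_iH$. Choose a polynomial $F_i$ over $\cO_k$ which vanishes on
$\mathbf H$ but not at $g_i$. If $\fp$ divides none of the $F_i(g_i)$, then the
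group $H\Gamma(\fa\fp)$ contains no $g_i$, and so meets none of these double
cosets.
\end{proof}

\begin{theorem}\label{thm:uniform}
If $\Gamma$ is a uniform lattice in $\Sp(n,1)$ and $n\ge4$, then
$d_f(C^*(\Gamma))=\infty$.
\end{theorem}

\begin{proof}
We use the notation of Section~\ref{sec:nonuniform}, and may take $\Gamma$ to be
a torsion-free congruence subgroup. As $k\ne\Q$, the form $h$ is definite at
some place, and hence anisotropic over $k$. In particular, all the arithmetic
subgroups below are cocompact. The space $X$ consists of the negative lines in
$\HH^{n+1}$. Its tangent space at the line through $x$ is $x^\perp$, with inner
product proportional to $\Ree h$.

Choose an orthogonal basis $e_0,\dots,e_n$ of $D^{n+1}$ with $e_0$ negative.
Choose non-zero anticommuting pure quaternions $i,j\in D$, and put $E=k(i)$ and
$E'=k(j)$. Consider the $k$-subgroups
\[
\mathbf M=\SU(e_0E+e_1E+e_2E),\quad
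\mathbf M'=\SU(e_0E'+e_1E'+e_3E'),\quad
\mathbf T=\SO(e_0k+e_1k)
\]
of $\mathbf G$, each acting trivially on the remaining basis vectors. The groups
$M=\Gamma\cap\mathbf M(k)$ and $M'=\Gamma\cap\mathbf M'(k)$ act cocompactly on
totally geodesic complex hyperbolic planes $W,W'\subset X$. The group
$Z_0=\Gamma\cap\mathbf T(k)\le M\cap M'$ is infinite cyclic, and acts
cocompactly on the geodesic $\ell\subset W\cap W'$ defined by $e_0\R+e_1\R$.

At a point of $\ell$ with real tangent vector $u$, the normal spaces of $\ell$
in $W$ and $W'$ are $ui\R+e_2(\R+i\R)$ and $uj\R+e_3(\R+j\R)$. They are
orthogonal. So a geodesic leaving $\ell$ perpendicularly inside one plane is
perpendicular to the other, and
\begin{equation}\label{eq:WW}
p_W(W')=p_{W'}(W)=\ell.
\end{equation}
We carry out the next three steps for $W$. They apply equally to $W'$, with $E'$
in place of $E$ and with $e_2$ and $e_3$ exchanged.

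\smallskip\noindent\emph{A positive divisor.}
Each two-dimensional subspace $\hat c\subset e_0E+e_1E+e_2E$ of signature
$(1,1)$ defines a complex geodesic $c\subset W$ whose stabilizer $M_c$ in $M$ is
cocompact. Infinitely many of these pass through the point $[e_0]$, and only
finitely many from each $M$-orbit do. So the compact K\"ahler surface
$S=M\backslash W$ contains infinitely many irreducible geodesic curves through
one point. Their classes in $H^2(S,\R)$ satisfy a non-trivial relation
\[
\sum_am_a[D_a]=\sum_bm_b'[D_b'],
\]
with positive coefficients and no curve appearing on both sides. Pairing with
the K\"ahler class shows that neither side is empty. Distinct irreducible curves
with a common point have positive intersection number, whence
\[
\Bigl(\sum_am_a[D_a]\Bigr)^2=\sum_{a,b}m_am_b'\,D_a\cdot D_b'>0.
\]
The lifts of the $D_a$ thus form a positive geodesic divisor $\cC$ for $M$.

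\smallskip\noindent\emph{Moving the divisor away from $\ell$.}
Let $\fp$ be a prime of large norm $q$, and put
\[
M_1=M\cap\Gamma(\fp),\qquad Z=Z_0\cap\Gamma(\fp),\qquad
C_c=M_c\cap M_1\quad(c\in\cC).
\]
Apply Lemma~\ref{lem:separation} to $\ell$ and to representatives of the
$M$-orbits in $\cC$. Since $M_1$ is normal in $M$, we obtain
\begin{align}
d(\ell,g\ell)&>2\delta&&(g\in\Gamma(\fp)\setminus Z),\label{eq:axes}\\
d(c,gc)&>\delta&&(c\in\cC,\ g\in M_1\setminus C_c).\label{eq:curves}
\end{align}
Keeping the same weights, define
\begin{equation}\label{eq:C1}
\cC_1=\{c\in\cC:d(c,g\ell)>2\delta\text{ for all }g\in M_1\}.
\end{equation}
We claim that $\cC_1$ is a positive geodesic divisor for $M_1$ when $q$ is large.

The group $\mathbf M$ has dimension $8$, the stabilizer of $\hat c$ in it has
dimension $4$, and $\mathbf T$ has dimension $1$. Counting points modulo $\fp$,
and using strong approximation for $\mathbf M$ \cite[Theorem~7.12]{PR}, we get
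\[
[M:M_1]\gg q^8,\qquad [M_c:C_c]=O(q^4),\qquad [Z_0:Z]=O(q).
\]
The geodesics $c\in\cC$ with $d(c,\ell)\le2\delta$ form finitely many
$Z_0$-orbits. So $\cC\setminus\cC_1$ consists of $O(q)$ orbits of $M_1$. In
$S_1=M_1\backslash W$, the $1$-neighbourhood of each of the corresponding curves
has volume $O(q^4)$. The forms $\theta_{\cC_1}$ and $\theta_\cC$ agree outside
these neighbourhoods, and are bounded independently of $\fp$. Therefore
\[
\int_{S_1}\theta_{\cC_1}\wedge\theta_{\cC_1}
=[M:M_1]\int_S\theta_\cC\wedge\theta_\cC+O(q^5)>0.
\]
We now fix a prime $\fp$ which is large enough for both $W$ and $W'$, and put
$M_1'=M'\cap\Gamma(\fp)$.

\smallskip\noindent\emph{Attaching Kazhdan groups.}
To each $M_1$-orbit in $\cC_1$ assign a non-zero vector in $e_3D+e_4D$, so that
different orbits receive non-proportional vectors. This is where we use
$n\ge4$. Write $f_c$ for the vector assigned to the orbit of $c$, and let
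$V_c\subset X$ be the quaternionic hyperbolic plane defined by
$\hat cD\oplus f_cD$. Since $M_1$ fixes $e_3$ and $e_4$, we have $gV_c=V_{gc}$
for $g\in M_1$. The normal space of $c$ in $W$ is $h$-orthogonal to $\hat c$ and
to $f_c$. As for \eqref{eq:WW}, it follows that
\begin{equation}\label{eq:WV}
p_W(V_c)=p_{V_c}(W)=c.
\end{equation}

We claim that there is $b>0$ such that
\begin{equation}\label{eq:VV}
p_{V_c}(V_{c'})\text{ lies within distance $b$ of $c$}
\qquad(c,c'\in\cC_1,\ c\ne c').
\end{equation}
This projection meets $c$, because $V_{c'}$ meets $W$. It is thus enough to bound
its diameter. If $d(c,c')>\delta$, then $d(V_c,V_{c'})>\delta$ by \eqref{eq:WV},
and $\diam p_{V_c}(V_{c'})\le\delta$ by \eqref{eq:contract}. Up to the action of
$M_1$, only finitely many other pairs remain. For such a pair, $c$ and $c'$ lie
in different orbits by \eqref{eq:curves}, so $f_c$ and $f_{c'}$ are not
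proportional. The subspaces defining $V_c$ and $V_{c'}$ then meet in the line
$(\hat c\cap\hat c')D$, which is rational and hence not isotropic. Thus $V_c$ and
$V_{c'}$ have no common point at infinity. If the projection were unbounded,
\eqref{eq:contract} would give an unbounded sequence in $V_{c'}$ at bounded
distance from $V_c$, and hence such a point. This proves \eqref{eq:VV}.

Let $c$ run over representatives of the $M_1$-orbits in $\cC_1$. For a second
large prime $\fq$, let $A_c$ be the stabilizer of $V_c$ in $C_c\Gamma(\fp\fq)$.
It is a lattice in $\Sp(2,1)\times\Sp(n-2)$, so it has property $(T)$, and it
contains $C_c$. By Lemma~\ref{lem:separation} with $\fa=\fp$, we may assume that
\begin{equation}\label{eq:deep}
d(c,ac)>2\delta+2b\qquad(a\in A_c\setminus C_c).
\end{equation}
Let $P$ be the abstract group obtained from $M_1$ by amalgamating each $A_c$
along $C_c$. By Proposition~\ref{prop:Hodge}, $(P,M_1)$ has relative property
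$(T)$, and hence so does $(P,Z)$. Define $P'$ in the same way from $M_1'$.

\smallskip\noindent\emph{The embedding.}
Put $L=P*_ZP'$. We show that the natural homomorphism $L\to\Gamma$ is injective.
The group $L$ is the fundamental group of a finite tree of groups, whose vertex
groups are $M_1$, $M_1'$ and the Kazhdan groups attached to them. To each vertex
of its Bass--Serre tree we associate, equivariantly, a translate of $W$, of $W'$,
or of one of the quaternionic planes. Call the vertex \emph{complex} or
\emph{quaternionic} accordingly. Let $v$ be the vertex with stabilizer $M_1$.

Let $g\in L\setminus M_1$. From the geodesic path joining $v$ to $gv$, delete
every interior complex vertex whose two neighbours on the path are quaternionic.
Let $W=Y_0,Y_1,\dots,Y_m=gW$ be the convex sets associated with the remaining
vertices. The path has length at least $2$ and its second vertex is not deleted,
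so $m\ge2$. We check the hypothesis of Lemma~\ref{lem:chain} at $Y_r$, where
$0<r<m$.

Suppose that $Y_r$ is complex. By translation and symmetry, we may take $Y_r=W$.
Its two neighbours on the path were not deleted, and they are not both
quaternionic. By \eqref{eq:WW} and \eqref{eq:WV}, their projections to $W$ are
either $g_1\ell$ and $g_2\ell$, with $g_1,g_2\in M_1$ and
$g_1^{-1}g_2\notin Z$, or $g_1\ell$ and some $c\in\cC_1$. They are more than
$2\delta$ apart by \eqref{eq:axes} or \eqref{eq:C1}.

Suppose that $Y_r$ is quaternionic, say $Y_r=V_c$ with $c$ one of the chosen
representatives. Its neighbours on the original path correspond to $a_1W$ and
$a_2W$, with $a_1,a_2\in A_c$ and $a_1^{-1}a_2\notin C_c$. So $Y_{r-1}$ is either
$a_1W$ or $a_1V_{c'}$ with $c'\ne c$. By \eqref{eq:WV} and \eqref{eq:VV}, its
projection to $V_c$ lies within $b$ of $a_1c$. Likewise, the projection of
$Y_{r+1}$ lies within $b$ of $a_2c$. They are more than $2\delta$ apart by
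\eqref{eq:deep}.

Lemma~\ref{lem:chain} now gives $gW\cap W=\emptyset$, so $g$ has non-trivial
image in $\Gamma$. Since $M_1$ embeds as well, $L$ is a subgroup of $\Gamma$, and
in particular it is residually finite. As $Z$ is infinite cyclic,
Theorem~\ref{thm:criterion} gives $d_f(C^*(L))=\infty$, and
Remark~\ref{rem:subgroups} concludes.
\end{proof}

\section{The exceptional group}\label{sec:F4}

In the octonionic hyperbolic plane $X$, two quaternionic planes can meet in a
single geodesic. This allows a shorter argument, valid for uniform and
non-uniform lattices alike.

\begin{theorem}\label{thm:F4}
If $\Gamma$ is a lattice in $\FF$, then $d_f(C^*(\Gamma))=\infty$.
\end{theorem}

\begin{proof}
By arithmeticity and Remark~\ref{rem:subgroups}, we may assume that $\Gamma$ is a
torsion-free congruence subgroup of the automorphism group $\mathbf G$ of an
Albert algebra over a totally real field $k\subset\R$. Over a number field, this
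algebra is an algebra $H_3(O,\gamma)$ of hermitian matrices
\cite[\S5.8]{SV}. Here $O$ is a totally definite octonion algebra, and
$\gamma=\langle-a_0,a_1,a_2\rangle$ is definite at all real places except the
given one, where the $a_r$ are positive. Multiplying $a_1$ by a norm from $O$
does not change the algebra, so we may assume that $a_0a_1$ is not a square in
$k$. The torus
\[
\mathbf T=\SO(\langle-a_0,a_1\rangle)\le\SO(\gamma)\le\mathbf G
\]
is then anisotropic over $k$ and split over $\R$. Hence $\Gamma\cap\mathbf T(k)$
is infinite cyclic, and acts cocompactly on a geodesic $\ell\subset X$.

Choose a quaternion subalgebra $D\subset O$. The stabilizer $\mathbf H$ of
$H_3(D,\gamma)$ is a $k$-subgroup containing $\mathbf T$. Its group of real
points is $\Sp(2,1)\cdot\Sp(1)$, which preserves a totally geodesic quaternionic
plane $V\supset\ell$.

The centralizer $\mathbf C$ of $\mathbf T$ is a connected $k$-group, with
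$\mathbf C(\R)=\mathbf T(\R)^0\times\Spin(7)$. The group $\Spin(7)$ fixes $\ell$
pointwise. The normal space of $\ell$ at a point can be identified with
$\Imm\OO\oplus\OO$, in such a way that the normal space of $\ell$ in $V$ is
$\Imm\HH\oplus\HH$. Then $\Spin(7)$ acts on $\Imm\OO$ through $\SO(7)$, and its
action on $\OO$ is generated by products of two multiplications by imaginary
units. Each of the conditions
\[
t(\Imm\HH)\cap\Imm\HH=0,\qquad t\HH\cap\HH=0
\]
holds for some $t\in\Spin(7)$. This is clear for the first. For the second, take
one unit in $\HH$ and one orthogonal to $\HH$, so that $t\HH=\HH^\perp$. By
analyticity, both conditions hold on a dense open subset of $\Spin(7)$. Since
$\mathbf C(k)$ is dense in $\mathbf C(\R)$ \cite[Theorem~7.7]{PR}, there is
$t\in\mathbf C(k)$ such that $V'=tV$ satisfies $V\cap V'=\ell$.

We claim that $p_V(V')$ and $p_{V'}(V)$ lie within some distance $b$ of $\ell$.
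Suppose that this fails for $p_V(V')$, say. By \eqref{eq:contract}, there are
points of $V'$ at bounded distance from $V$ and arbitrarily far from $\ell$.
Translating by $\Gamma\cap\mathbf T(k)$, we may assume that their projections to
$\ell$ stay bounded. They then accumulate at a common point at infinity of $V$
and $V'$ which is not an endpoint of $\ell$. A ray from $\ell$ to this point lies
in $V\cap V'$, a contradiction.

For a large prime $\fp$, let $P$, $P'$ and $Z$ be the intersections of
$\Gamma(\fp)$ with $\mathbf H(k)$, $t\mathbf H(k)t^{-1}$ and $\mathbf T(k)$.
The groups $P$ and $P'$ are lattices in copies of $\Sp(2,1)\cdot\Sp(1)$, so they
have property $(T)$, and both contain $Z\cong\Z$. By Lemma~\ref{lem:separation},
we may assume that $d(\ell,g\ell)>2\delta+2b$ for all
$g\in\Gamma(\fp)\setminus Z$. The translates of $V$ and $V'$ along any geodesic
path of length at least $2$ in the Bass--Serre tree of $P*_ZP'$ then satisfy the
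hypothesis of Lemma~\ref{lem:chain}. As before, $P*_ZP'$ embeds into $\Gamma$,
and Theorem~\ref{thm:criterion} applies.
\end{proof}

\begin{remark}\label{rem:open}
Our method needs Kazhdan subgroups of infinite index, and we know of none in the
lattices of $\Sp(2,1)$. In a uniform lattice of $\Sp(3,1)$ they exist, but two
quaternionic planes through a common point share a quaternionic line, so
\eqref{eq:VV} fails. We do not know whether these two families of lattices have
the LLP. The question for general Kazhdan groups also remains open.
\end{remark}

\begin{thebibliography}{Brown06}

\bibitem[Beh06]{Behrstock}
J.~Behrstock,
\emph{Asymptotic geometry of the mapping class group and Teichm\"uller space},
Geom. Topol. \textbf{10} (2006), 1523--1578.

\bibitem[BHV08]{BHV}
B.~Bekka, P.~de~la~Harpe, and A.~Valette,
\emph{Kazhdan's Property $(T)$}, Cambridge University Press, 2008.

\bibitem[Brown06]{Brown}
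N.~P.~Brown,
\emph{Invariant means and finite representation theory of $C^*$-algebras},
Mem. Amer. Math. Soc. \textbf{184} (2006), no.~865.

\bibitem[Cor92]{Corlette}
K.~Corlette,
\emph{Archimedean superrigidity and hyperbolic geometry},
Ann. of Math. (2) \textbf{135} (1992), 165--182.

\bibitem[EK22]{EK}
V.~Emery and I.~Kim,
\emph{Quaternionic hyperbolic lattices of minimal covolume},
Forum Math. Sigma \textbf{10} (2022).

\bibitem[FFW26]{FFW}
F.~Fournier-Facio and R.~Willett,
\emph{The Local Lifting Property, Property FD, and stability of approximate
representations}, arXiv:2603.18456 (2026).

\bibitem[Git99]{Gitik}
R.~Gitik,
\emph{Ping-pong on negatively curved groups},
J. Algebra \textbf{217} (1999), 65--72.

\bibitem[GS92]{GS}
M.~Gromov and R.~Schoen,
\emph{Harmonic maps into singular spaces and $p$-adic superrigidity for lattices
in groups of rank one}, Publ. Math. IH\'ES \textbf{76} (1992), 165--246.

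\bibitem[Ioa26]{Ioana}
A.~Ioana,
\emph{Failure of the local lifting property for the full group $C^*$-algebra of
$\F_2\times\F_2$}, arXiv:2611.36797 (2026).

\bibitem[ISW20]{ISW}
A.~Ioana, P.~Spaas, and M.~Wiersma,
\emph{Cohomological obstructions to lifting properties for full $C^*$-algebras
of property $(T)$ groups}, arXiv:2006.01874 (2020).

\bibitem[Jol05]{Jolissaint}
P.~Jolissaint,
\emph{On property $(T)$ for pairs of topological groups},
Enseign. Math. (2) \textbf{51} (2005), 31--45.

\bibitem[JP95]{JP}
M.~Junge and G.~Pisier,
\emph{Bilinear forms on exact operator spaces and $B(H)\otimes B(H)$},
Geom. Funct. Anal. \textbf{5} (1995), 329--363.

\bibitem[Kir93]{Kirchberg}
E.~Kirchberg,
\emph{On non-semisplit extensions, tensor products and exactness of group
$C^*$-algebras}, Invent. Math. \textbf{112} (1993), 449--489.

\bibitem[NR98]{NR}
T.~Napier and M.~Ramachandran,
\emph{The $L^2$ $\bar\partial$-method, weak Lefschetz theorems, and the topology
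of K\"ahler manifolds}, J. Amer. Math. Soc. \textbf{11} (1998), 375--396.

\bibitem[Nor83]{Nori}
M.~V.~Nori,
\emph{Zariski's conjecture and related problems},
Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{16} (1983), 305--344.

\bibitem[Pis23]{Pisier}
G.~Pisier,
\emph{The lifting property for $C^*$-algebras: from local to global?},
arXiv:2304.01667 (2023).

\bibitem[PR94]{PR}
V.~Platonov and A.~Rapinchuk,
\emph{Algebraic Groups and Number Theory}, Academic Press, 1994.

\bibitem[Roy26a]{Roydor}
J.~Roydor,
\emph{On local embeddability into $C^*(\F_\infty)$}, arXiv:2611.32364 (2026).

\bibitem[Roy26b]{RoydorF2}
J.~Roydor,
\emph{$C^*(\F_2\times\F_2)$ fails the local lifting property},
arXiv:2611.31147 (2026).

\bibitem[SV00]{SV}
T.~A.~Springer and F.~D.~Veldkamp,
\emph{Octonions, Jordan Algebras and Exceptional Groups}, Springer, 2000.

\bibitem[Tho10]{Thom}
A.~Thom,
\emph{Examples of hyperlinear groups without factorization property},
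Groups Geom. Dyn. \textbf{4} (2010), 195--208.

\end{thebibliography}
\end{document}
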